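\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\wt}{wt}

\title[Dehn functions of metabelian groups]{Dehn functions of metabelian groups:\\ polynomial bounds and embeddings}
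\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dehn function, metabelian group, solvable linear group, Bieri--Strebel invariant}
\subjclass{20F65 (20F16, 20F05, 20F69)}

\begin{document}

\begin{abstract}
Baumslag and Remeslennikov proved that every finitely generated metabelian group embeds in a finitely presented metabelian group. We prove that the larger group can be chosen to have polynomially bounded Dehn function, and we obtain the analogous result for solvable linear groups. Both statements follow from a criterion in terms of absolute values on the underlying module. For expansive modules the criterion is sharp, and its failure forces the Dehn function to be at least exponential. In particular, every finitely presented metabelian group with torsion derived subgroup has polynomially bounded Dehn function. Our proof adapts the doubling technique of Ascari, Bertolotti, Italiano, Llosa Isenrich and Migliorini.
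\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A classical way to study a finitely generated group is to place it inside a finitely presented one. The Dehn function of the larger group then measures how efficiently finitely many relations account for the original ones. For metabelian groups such an embedding can be found without leaving the class. We show that it can be found at polynomial cost:

\begin{maintheorem}\label{main:embedding}
Every finitely generated metabelian group embeds in a finitely presented metabelian group whose Dehn function is bounded above by a polynomial.
\end{maintheorem}

Below we describe the history of this problem, state the criterion from which Theorem~\ref{main:embedding} follows, and outline the method.

\subsection{Embeddings of metabelian groups}
Baumslag \cite{Bau} and Remeslennikov \cite{Rem} embedded every finitely generated metabelian group in a finitely presented one. Birget, Olshanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group embeds in a group with polynomially bounded Dehn function if and only if its word problem is in NP. Their theorem applies to metabelian groups, but the groups it produces are far from solvable. One would like to have both conclusions at once.

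\begin{question}\label{qn:embedding}
Does every finitely generated metabelian group embed in a finitely presented metabelian group with polynomially bounded Dehn function?
\end{question}

Arzhantseva and Osin \cite{AO}, answering a question of the authors of \cite{BORS}, constructed such embeddings for the solvable Baumslag--Solitar groups. Cornulier and Tessera \cite{CT10} improved their bound to a quadratic one, and proved a quadratic bound for Baumslag's finitely presented groups containing the lamplighter groups $\Z/p\wr\Z$. Their method realises these groups as cocompact lattices in affine groups over products of local fields. For $\Z\wr\Z$ the picture is different: Kassabov and Riley \cite{KR} showed that the overgroup given by Baumslag's construction has exponential Dehn function. Wang \cite{Wang} embedded wreath products of free abelian groups, and hence free metabelian groups, in metabelian groups with exponential Dehn function. To our knowledge, Question~\ref{qn:embedding} was open even for $\Z\wr\Z$.

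Theorem~\ref{main:embedding} answers it in general. For $\Z\wr\Z$ one can take
\[
\Z\bigl[t^{\pm1},(1+t)^{-1},\tfrac16\bigr]\rtimes\Z^4,
\]
where the generators of $\Z^4$ act as multiplication by $t$, $1+t$, $2$ and $3$. We also strengthen Thomson's embedding theorem \cite{Tho} for solvable linear groups. Here linear means linear over a field, of any characteristic.

\begin{maintheorem}\label{main:linear}
Every finitely generated solvable linear group embeds in a finitely presented solvable linear group whose Dehn function is bounded above by a polynomial.
\end{maintheorem}

\subsection{A criterion for polynomial Dehn function}
After passing to a subgroup of finite index, a finitely generated metabelian group is an extension
\begin{equation}\label{eq:ext}
1\longrightarrow A\longrightarrow G\longrightarrow \Z^n\longrightarrow 1
\end{equation}
with $A$ abelian. Conjugation makes $A$ a finitely generated module over $\Lambda=\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$. We write $t^q$ for the monomial with exponent $q\in\Z^n$.

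A \emph{place} of $A$ is a ring homomorphism $\psi$ from $\Lambda$ to a field with an absolute value, such that $\psi(\Ann A)=0$. Its \emph{weight} is the vector $\chi\in\R^n$ defined by $|\psi(t^q)|=e^{-\langle\chi,q\rangle}$. Two weights are \emph{opposite} if they are non-zero and one is a negative multiple of the other. We call $A$ \emph{expansive} if no archimedean place has weight zero. Equivalently, the polynomials in $\Ann A$ have no common zero on the unit torus of $\C^n$. The name comes from the dual dynamical system \cite{Sch}, whose non-expansive half-spaces are described by the directions of the weights \cite{ELMW}.

The theorem of Bieri and Strebel \cite{BS} says that finite presentability of $G$ is governed by the non-archimedean weights. The Dehn function also sees the archimedean ones.

\begin{maintheorem}\label{main:criterion}
Let $G$ be a finitely generated group as in \eqref{eq:ext}.
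\begin{enumerate}
\item If $A$ is expansive and has no opposite weights, then $G$ is finitely presented and its Dehn function is bounded above by a polynomial.
\item If $A$ has opposite weights and $G$ is finitely presented, then $\delta_G(N)\succcurlyeq 2^N$.
\end{enumerate}
\end{maintheorem}

The extension need not split, and there is no restriction on the rank or the Krull dimension of $A$. For expansive modules Theorem~\ref{main:criterion} decides when the Dehn function is polynomially bounded, and excludes growth strictly between polynomial and exponential. The main content is part (1). Part (2) is a version of the familiar obstruction for Sol and the Baumslag--Solitar groups; compare \cite{KR}, and see \cite{CT17} for the dichotomy in Lie groups. A torsion module has no archimedean places, which gives:

\begin{maincorollary}\label{main:torsion}
Every finitely presented metabelian group with torsion derived subgroup has polynomially bounded Dehn function.
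\end{maincorollary}

Theorem~\ref{main:criterion} does not cover all metabelian groups. The following case is not needed for Theorems~\ref{main:embedding} and~\ref{main:linear}, and we leave it open.

\begin{question}
Does Theorem~\ref{main:criterion}(1) hold without the assumption that $A$ is expansive?
\end{question}

\subsection{Doubling the scale}
Our starting point is the \emph{doubling technique} of Ascari, Bertolotti, Italiano, Llosa Isenrich and Migliorini \cite{ABILM}, who used it to bound Dehn functions of subgroups of products of free groups. They show that certain substitutions of length two send their relators to words of bounded area, with a bound that does not depend on the size of the alphabet. A substitution of length $N$ is a composition of about $\log_2N$ of these, so it has polynomial cost.

If $A$ has prime exponent $p$, the Frobenius substitution $t_i\mapsto t_i^p$ preserves the relations of the module and suggests a similar argument. In characteristic zero there is no such substitution in general. We therefore double a \emph{scale} instead, and let the alphabet grow with it. At scale $r$ the letters are the elements of $G$ represented by words of length at most about $e^r$ whose projection to $\Z^n$ has diameter at most $r$. We show that a triangular relation at scale $r$ follows from boundedly many triangular relations at scale $r/2$. It is essential that an element of $A$ with a very long expression counts as one letter: if we treated its monomials separately, each doubling would cost a polynomial factor rather than a constant.

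Two older ideas also enter. The passage from a subdivision property to a polynomial bound is the one used by Gromov \cite[5.F]{Gro} and Papasoglu \cite{Pap} for groups with simply connected asymptotic cones, although our scale is not the word metric. The induction on the radius of a Euclidean ball in Section~\ref{sec:commute} is modelled on that of Bieri and Strebel \cite{BS}. We use a compactness argument, so the degree of the polynomial, which depends on the group, is not made explicit.

\subsection*{Structure}
\begin{itemize}
\item Section~\ref{sec:prelim} fixes notation and formulates doubling as a criterion for an arbitrary finitely generated group.
\item Section~\ref{sec:upper} verifies this criterion for expansive modules without opposite weights, proving Theorem~\ref{main:criterion}(1).
\item Section~\ref{sec:applications} contains the lower bound and the proofs of the remaining main results.
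\item Appendix~\ref{sec:appendix} proves three estimates for Laurent polynomials.
\end{itemize}

\subsection*{Guide for the reader}
Section~\ref{sec:applications} uses only Section~\ref{sec:prelim} and the statement of Theorem~\ref{main:criterion}(1). The appendix involves no group theory, and its results can be taken on trust in a first reading of Section~\ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}

We write $[g,h]=ghg^{-1}h^{-1}$, and $B_\rho$ for the closed Euclidean ball of radius $\rho$ about $0\in\R^n$.

\subsection{Area and Dehn functions}
Let $\cR$ be a subset of a free group. We denote by $\Area_\cR(w)$ the least number of conjugates of elements of $\cR^{\pm1}$ whose product is $w$. The area of a set is the supremum of the areas of its elements. For a homomorphism $\Theta$ of free groups we have
\begin{equation}\label{eq:area}
\Area_{\cR'}(\Theta(w))\le \Area_{\cR}(w)\cdot\Area_{\cR'}(\Theta(\cR)).
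\end{equation}
A word is \emph{null} if it represents the identity. The Dehn function $\delta_G(N)$ of a finite presentation is the largest area of a null word of length at most $N$. We write $f\preccurlyeq g$ if $f(N)\le Cg(CN+C)+CN+C$ for some $C$. Up to the resulting equivalence, $\delta_G$ depends neither on the presentation nor on passage to a subgroup of finite index. Having a polynomially bounded Dehn function is preserved by finite direct products.

\subsection{Laurent polynomials and places}
For $f$ in $\Lambda$ or $\Lambda^s$, let $\supp f\subset\Z^n$ be the set of exponents occurring in $f$, and let $\rad f$ be the largest Euclidean norm of such an exponent, with $\rad 0=0$. The norms $\|f\|_1$ and $\|f\|_\infty$ are those of the coefficients.

By Ostrowski's theorem, an archimedean place can be taken to have values in $\C$, with absolute value a positive power of the usual one. Any positive power of a non-archimedean absolute value is again an absolute value.

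\begin{lemma}\label{lem:functional}
If $\psi\colon\Lambda\to K$ is a place of $A$, then there is a non-zero additive map $\phi\colon A\to K$ with $\phi(\lambda a)=\psi(\lambda)\phi(a)$ for all $\lambda\in\Lambda$ and $a\in A$.
\end{lemma}
\begin{proof}
The prime $\ker\psi$ contains $\Ann A$ and $A$ is finitely generated, so $A\otimes_\Lambda K\ne0$. Compose $A\to A\otimes_\Lambda K$ with a non-zero linear form.
\end{proof}

Put $\Lambda_\chi=\Z[t^q:\langle\chi,q\rangle\ge0]$. Bieri and Strebel \cite{BS} proved that if the group $G$ in \eqref{eq:ext} is finitely presented and $\chi\neq0$, then $A$ is finitely generated over $\Lambda_\chi$ or over $\Lambda_{-\chi}$.

\begin{lemma}\label{lem:BS}
If $G$ is finitely presented, then no two non-archimedean places of $A$ have opposite weights.
\end{lemma}
\begin{proof}
Let $\psi$ be non-archimedean of weight $\chi\ne0$, and let $\phi$ be as in Lemma~\ref{lem:functional}. Then $|\psi|\le1$ on $\Lambda_\chi$, whereas $\phi(A)$ is unbounded. So $A$ is not finitely generated over $\Lambda_\chi$, and the theorem just quoted applies.
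\end{proof}

\subsection{The doubling criterion}
A \emph{gauge} on a finitely generated group $G$ is a function $\|\cdot\|\colon G\to[0,\infty)$ which is bounded above by a word length and whose sublevel sets
\[
S_r=\{g\in G:\|g\|\le r\}
\]
are finite. In the free group on symbols $[g]$, $g\in G$, the set of \emph{triangles at scale $r$} is
\[
\cT_r=\{[g][h][gh]^{-1}: g,h,gh\in S_r\}.
\]

\begin{lemma}\label{lem:fan}
If all letters and all prefixes of a null word $w$ of length $N$ represent elements of $S_r$, and so do the inverses of its letters, then $\Area_{\cT_r}(w)\le N$.
\end{lemma}
\begin{proof}
Let $w=x_1\cdots x_N$ and let $p_i$ be the element represented by $x_1\cdots x_i$. Each word $[p_{i-1}]x_i[p_i]^{-1}$ lies in $\cT_r^{\pm1}$, and their product is $[1]w[1]^{-1}$.
\end{proof}

\begin{theorem}[Doubling]\label{thm:doubling}
Suppose that $G$ has a gauge for which there is $\eta\in(0,1)$ with the following properties.
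\begin{enumerate}
\item[(D1)] There is $M$ such that, for all large $r$, every element of $S_r$ is a product of $M$ elements of $S_{\eta r/2}$.
\item[(D2)] For every $L$ there is $M'$ such that, for all large $r$, every null word of length at most $L$ over $S_{\eta r}$ has $\cT_r$-area at most $M'$.
\end{enumerate}
Then $G$ is finitely presented and $\delta_G$ is bounded above by a polynomial.
\end{theorem}
\begin{proof}
Take $L=3M$ and $M'\ge2$. Choose $r_0\ge1$ such that $S_{r_0}$ generates $G$ and both properties hold for $r\ge r_0$. For every $g$ with $\|g\|>r_0$ fix a factorisation $g=g_1\cdots g_M$ with $\|g_i\|\le\eta\|g\|/2$. Define a homomorphism $\Theta$ to the free group on $S_{r_0}$ recursively, by
\[
\Theta[g]=[g]\ \text{ if }\|g\|\le r_0,\qquad \Theta[g]=\Theta[g_1]\cdots\Theta[g_M]\ \text{ otherwise.}
\]
The word $\Theta[g]$ represents $g$. Put $r_1=2r_0/\eta$, let $\cR$ be the finite set $\Theta(\cT_{r_1})$, and let $\alpha(r)=\Area_\cR(\Theta(\cT_r))$. Thus $\alpha(r)\le1$ for $r\le r_1$.

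Let $r\ge r_1$ and $T\in\cT_r$. Replace each letter of $T$ of gauge greater than $r_0$ by its factorisation. This gives a null word $T'$ of length at most $3M$ over $S_{\eta r/2}$ with $\Theta(T')=\Theta(T)$. By (D2) at scale $r/2$ and \eqref{eq:area},
\[
\alpha(r)\le M'\alpha(r/2).
\]
Hence $\alpha(r)\le M'r^{\log_2M'}$ for $r\ge1$.

Finally, let $w$ be a null word of length $N$ over $S_{r_0}$. Its subwords and their inverses have gauge at most $cN$, for a constant $c$. Since $\Theta(w)=w$, Lemma~\ref{lem:fan} and \eqref{eq:area} give $\Area_\cR(w)\le N\alpha(cN)$. So $\langle S_{r_0}\mid\cR\rangle$ presents $G$ and has polynomially bounded Dehn function.
\end{proof}

\section{Extensions with an expansive module}\label{sec:upper}

Throughout this section $G$ is a finitely generated group as in \eqref{eq:ext}, with $n\geq1$, and $A$ is expansive and has no opposite weights. We verify the hypotheses of Theorem~\ref{thm:doubling} in the following steps.
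\begin{enumerate}
\item \textbf{The gauge}: we measure a word by the diameter of its projection to $\Z^n$ and by the logarithm of its length.
\item \textbf{Estimates in the module}: large coefficients can be traded for slightly larger supports, relations have small derivations, and elements can be pushed to at least one side of every hyperplane.
\item \textbf{The limit group}: we pass to a limit of scales. This turns the uniform bound (D2) into the statement that a group $\wh G$ is presented by its local relations.
\item \textbf{Commutators}: the local relations force the kernel of the projection to be abelian.
\item \textbf{Module relations}: they also imply all linear relations in this kernel.
\item \textbf{Conclusion}: we return to finite scales.
\end{enumerate}

\subsection{The gauge}
Let $\tau_1,\dots,\tau_n\in G$ lift the standard basis of $\Z^n$, and put $\sigma(q)=\tau_1^{q_1}\cdots\tau_n^{q_n}$. Choose module generators $a_1,\dots,a_s$ of $A$ that include all commutators $[\tau_i^{\pm1},\tau_j^{\pm1}]$. Put $F=\Lambda^s$ and let $\pi\colon F\to A$ be the corresponding surjection. The $\tau_i$ and $a_j$ generate $G$. The \emph{trace} $\tr w\subset\Z^n$ of a word $w$ in these generators is the set of images of its prefixes. We define
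\[
\|g\|=\min\bigl\{\max\{\diam\tr w,\ \log(1+|w|)\}: w\text{ represents }g\bigr\}.
\]
This is a gauge on $G$, and $\|g^{-1}\|=\|g\|$.

\begin{lemma}\label{lem:collect}
\leavevmode
\begin{enumerate}
\item A word $w$ with $\tr w\subset B_\rho$ represents an element $\pi(f)\sigma(q)$ with $|q|\le\rho$, $\rad f\le\rho$ and $\|f\|_1\le(1+n\rho)|w|$.
\item The word $\sigma(q)$ has length at most $n|q|$, and its trace has diameter at most $|q|$. The element $\pi(f)$ is represented by a word of length at most $(1+2n\rad f)\|f\|_1$ with trace in $B_{\rad f}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The trace of $\sigma(q)$ lies in the box with opposite corners $0$ and $q$. Writing $\pi(f)$ as a product of conjugates $\sigma(q)a_j^{\pm1}\sigma(q)^{-1}$ gives (2).

For (1), read $w$ from left to right, keeping the prefix in the form $\pi(f)\sigma(q)$. A letter $a_j^{\pm1}$ adds one monomial with exponent $q$ to $f$. A letter $\tau_i^{\pm1}$ has to be moved across at most $n|q|$ letters of $\sigma(q)$. Each move produces a commutator conjugated by a prefix of $\sigma(q)$, and so adds to $f$ one monomial with exponent in $B_\rho$.
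\end{proof}

\subsection{Estimates in the module}
The next three propositions are proved in Appendix~\ref{sec:appendix}. We use a single constant $C\ge1$ for all of them.

\begin{proposition}[Carrying]\label{prop:carry}
There is $\nu\in\Ann A$ such that every $f$ in $\Lambda$ or $F$ satisfies $\|f\|_\infty\le2\|\nu f\|_\infty$ and can be written as $f=\nu f'+f''$ with
\[
\|f''\|_\infty\le C,\qquad \rad f',\ \rad f''\le\rad f+C\log(2+\|f\|_\infty).
\]
\end{proposition}

\begin{proposition}[Relations]\label{prop:relations}
There are $\kappa_1,\dots,\kappa_l\in\ker\pi$ such that every $f\in\ker\pi$ can be written as $f=\sum h_j\kappa_j$ with $h_j\in\Lambda$ and
\[
\|h_j\|_\infty\le C(1+\|f\|_\infty),\qquad \rad h_j\le C\bigl(\rad f+\log(2+\|f\|_\infty)\bigr).
\]
\end{proposition}

\begin{proposition}[Pushing]\label{prop:push}
There are a set $U$ of unit vectors in $\R^n$ and $\theta\in(0,1]$ such that:
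\begin{enumerate}
\item any two unit vectors $e,e'\notin U$ satisfy $|e+e'|\ge\theta$;
\item for every $\xi\in U$ and every integer $\ell\ge1$ there is $\lambda\in1+\Ann A$ with
\[
\|\lambda\|_\infty\le C\ell^n,\qquad \supp\lambda\subset\{q:\langle\xi,q\rangle\ge\ell,\ |q|\le C\ell\}.
\]
\end{enumerate}
\end{proposition}

\subsection{The limit group}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and a sequence $r_k\to\infty$. None of our constants will depend on these choices. We write ${}^*X$ for the ultrapower of $X$, and apply $\pi$, $\sigma$ and all algebraic operations termwise. For a sequence of numbers or vectors put $\Lim x_k=\lim_\omega x_k/r_k$.

Let $\wh Q$ be the group of those $q\in{}^*\Z^n$ with $\Lim|q_k|<\infty$. The \emph{position} of $q$ is $\bar q=\Lim q_k$. Every point of $\R^n$ is a position.

A sequence of words $(w_k)$ is \emph{light} if $\Lim\log(1+|w_k|)=0$ and its \emph{width} $\Lim\diam\tr w_k$ is finite. Let $\wh G\le{}^*G$ be the subgroup of elements represented by light sequences. An element has \emph{width at most $\delta$} if some light sequence of width at most $\delta$ represents it. The group $\wh G$ maps onto $\wh Q$, and we denote the kernel by $\wh A$.

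Similarly, $\wh F$ consists of the $f\in{}^*F$ with $\Lim\log(2+\|f_k\|_\infty)=0$ whose \emph{radius} $\Lim\rad f_k$ is finite. We define $\wh\Lambda$ in the same way. Since a ball contains only polynomially many lattice points, one may replace $\|\cdot\|_\infty$ by $\|\cdot\|_1$ in this definition. In particular, $\wh F$ is a $\wh\Lambda$-module.

\begin{lemma}\label{lem:limit}
There is a constant $C_0\ge1$ such that the following hold for every $\delta>0$.
\begin{enumerate}
\item If $\Lim\|g_k\|\le\delta$, then $g=(g_k)$ lies in $\wh G$ and has width at most $C_0\delta$. If $g\in\wh G$ has width at most $\delta$, then $\Lim\|g_k\|\le\delta$.
\item An element of $\wh A$ of width at most $\delta$ equals $\pi(f)$ for some $f\in\wh F$ of radius at most $\delta$. If $f\in\wh F$ has radius at most $\delta$, then $\pi(f)$ has width at most $2\delta$. For $q\in\wh Q$, the element $\sigma(q)$ has width at most $|\bar q|$.
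\item Every $f$ in $\wh F$ or $\wh\Lambda$ is a finite sum $\sum t^{q_i}f_i$, where each $f_i$ has radius at most $\delta$ and each $q_i\in\wh Q$ is a sequence of points of the supports of the terms of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) is Lemma~\ref{lem:collect}. The second statement in (1) follows from the definitions. For the first, Lemma~\ref{lem:collect} gives $g_k=\pi(f_k)\sigma(q_k)$ with $|q_k|,\rad f_k\le\|g_k\|$ and $\|f_k\|_1\le(1+n\|g_k\|)e^{\|g_k\|}$. By Proposition~\ref{prop:carry} we can replace $f_k$ by an element with bounded coefficients whose radius is at most a constant times $1+\|g_k\|$. Now apply (2).

For (3), cut the $k$-th term of $f$ along a grid of cubes of diameter $\delta r_k$. The number of cubes meeting its support is bounded, and hence constant, $\omega$-almost surely. Choose one point of the support in each of them.
\end{proof}

Let $\eps\in(0,1)$. A \emph{letter} is an element of $\wh G$ of width at most $\eps$. The inverse of a letter is a letter. A \emph{chain} is a finite sequence $g_1,\dots,g_m$ of letters. Its \emph{vertices} are the positions of the images in $\wh Q$ of the products $g_1\cdots g_i$, for $0\le i\le m$. Consecutive vertices are at distance at most $\eps$. A chain is \emph{closed} if its product lies in $\wh A$, and \emph{null} if its product is $1$.

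For $q\in\wh Q$ and an integer $K\ge1$ with $K\eps\ge|\bar q|$, put $q^{(j)}=\lfloor jq/K\rfloor$, rounding each coordinate. The \emph{straight chain to $q$} with $K$ steps consists of the letters $\sigma(q^{(j)}-q^{(j-1)})$ for $1\le j\le K$. Its product maps to $q$, and its vertices are the points $j\bar q/K$.

\begin{lemma}\label{lem:generate}
For every $\eps$, the letters generate $\wh G$.
\end{lemma}
\begin{proof}
Using straight chains, it suffices to consider an element of $\wh A$. By Lemma~\ref{lem:limit}(2) and (3), such an element is a finite sum of terms $t^{q_i}u_i$ with each $u_i\in\wh A$ a letter. Each term is the conjugate of $u_i$ by a straight chain to $q_i$.
\end{proof}

From now on we fix
\[
C_1=14C+4,\qquad \eps=\min\{\theta^2/100,\ C_1^{-2}\}.
\]
Let $\Gamma$ be the group generated by the letters, with one defining relator for each null chain whose set of vertices has diameter at most $1$. By definition:
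\begin{equation}\label{eq:local}
\parbox{0.82\linewidth}{two chains with the same product in $\wh G$, whose vertices lie in a common ball of radius $1/2$, are equal in $\Gamma$.}
\end{equation}
Our goal is to show that the natural map $\Gamma\to\wh G$ is injective.

\subsection{Commutators}\label{sec:commute}
A \emph{lasso} is a chain $\gamma\beta\gamma^{-1}$, where $\gamma$ is an initial part of a straight chain and $\beta$ is a closed chain of four letters. Its \emph{tip} is the last vertex $p$ of $\gamma$. All its vertices lie within $2\eps$ of the segment $[0,p]$.

\begin{lemma}\label{lem:lasso}
A closed chain with vertices in $B_\rho$ is equal in $\Gamma$ to a product of lassos with tips in $B_\rho$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_m$ be the chain, and let $q_i\in\wh Q$ be the image of $g_1\cdots g_i$. Fix a large $K$ and let $\gamma_i$ be the straight chain to $q_i$ with $K$ steps. As $\gamma_0$ and $\gamma_m$ are trivial in $\Gamma$, our chain is the product of the chains $\gamma_{i-1}g_i\gamma_i^{-1}$.

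Fix $i$, and write $\gamma_{i-1}=x_1\cdots x_K$ and $\gamma_i=y_1\cdots y_K$. Put $z_j=\sigma(q_i^{(j)}-q_{i-1}^{(j)})$ for $0\le j<K$, and $z_K=g_i$. These are letters, since $|\bar q_i-\bar q_{i-1}|\le\eps$. Let $D_j=x_1\cdots x_j\,z_j\,(y_1\cdots y_j)^{-1}$. Then $D_0=1$, $D_K=\gamma_{i-1}g_i\gamma_i^{-1}$, and
\[
D_jD_{j-1}^{-1}=(x_1\cdots x_{j-1})\,\bigl(x_jz_jy_j^{-1}z_{j-1}^{-1}\bigr)\,(x_1\cdots x_{j-1})^{-1}
\]
is a lasso with tip in $B_\rho$.
\end{proof}

\begin{lemma}\label{lem:retract}
Let $\rho\ge1/2$, and consider a lasso whose tip $p$ satisfies $|p|\le\rho+\eps$. If $|p|\le\rho-7\eps$ or $-p/|p|\in U$, then the lasso is equal in $\Gamma$ to a closed chain with vertices in $B_{\rho-5\eps}$.
\end{lemma}
\begin{proof}
In the first case the lasso itself has this property. So assume that $|p|>\rho-7\eps\ge1/4$ and $\xi=-p/|p|\in U$. Write the lasso as $\gamma\beta\gamma^{-1}$. The product $u$ of $\beta$ has width at most $4\eps$, so $u=\pi(f)$ with $f\in\wh F$ of radius at most $4\eps$.

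Apply Proposition~\ref{prop:push}(2) with $\ell=\lceil14\eps r_k\rceil$ for each $k$. This gives $\lambda\in\wh\Lambda$ with $u=\pi(\lambda f)$. Cutting $\lambda f$ by Lemma~\ref{lem:limit}(3), we obtain a finite sum $u=\sum t^{q_i}u_i$ in which each $u_i\in\wh A$ is a letter and
\[
\langle\xi,\bar q_i\rangle\ge10\eps,\qquad|\bar q_i|\le C_1\eps.
\]
Since $C_1^2\eps\le1\le4|p|$, we have
\[
|p+\bar q_i|^2\le|p|^2-20\eps|p|+C_1^2\eps^2\le(|p|-8\eps)^2.
\]
Therefore $p+\bar q_i\in B_{\rho-7\eps}$.

Split $\gamma=\gamma'\gamma''$ at its last vertex $p_0$ in $B_{\rho-5\eps}$, so that $|p-p_0|\le7\eps$. Let $q\in\wh Q$ be the image of $\gamma''$, and let $\gamma_i$ be a straight chain to $q+q_i$. The chains $\gamma''\beta\gamma''^{-1}$ and $\prod_i\gamma_iu_i\gamma_i^{-1}$ both have product $t^qu$. Their vertices lie in the ball of radius $(C_1+9)\eps\le1/2$ about $0$, so they are equal in $\Gamma$ by \eqref{eq:local}. Thus the lasso equals
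\[
\gamma'\Bigl(\prod_i\gamma_iu_i\gamma_i^{-1}\Bigr)\gamma'^{-1}.
\]
The vertices of this chain lie on the segments $[0,p_0]$ and $[p_0,p+\bar q_i]$, all of which are contained in $B_{\rho-5\eps}$.
\end{proof}

\begin{proposition}\label{prop:abelian}
Any two closed chains commute in $\Gamma$.
\end{proposition}
\begin{proof}
Let $P(\rho)$ be the statement that two closed chains commute whenever their vertices lie in a common ball of radius $\rho$, with arbitrary centre. Since $\wh A$ is abelian, $P(1/2)$ follows from \eqref{eq:local}. It suffices to deduce $P(\rho+\eps)$ from $P(\rho)$ for $\rho\ge1/2$.

Put $R=\rho+\eps$, and take two closed chains with vertices in a ball of radius $R$ and centre $c$. Note that $|c|\le R$. Conjugating both by a straight chain to an element of position $-c$, we may assume that their vertices lie in $B_R$. By Lemma~\ref{lem:lasso} we may assume that they are lassos, with tips $p,p'\in B_R$. Choose unit vectors $e,e'$ with $p=|p|e$ and $p'=|p'|e'$. We distinguish two cases.

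\emph{Lemma~\ref{lem:retract} applies to one of the lassos, say the first.} The ball of radius $\rho$ centred at $5\eps e'$ contains both $B_{\rho-5\eps}$ and the $2\eps$-neighbourhood of $[0,Re']$. So the lassos commute by $P(\rho)$.

\emph{It applies to neither.} Then $-e,-e'\notin U$, and so $|e+e'|\ge\theta$. The point $z=R(e+e')/4$ satisfies $|z|\le R/2$ and
\[
|Re-z|^2=|Re'-z|^2=R^2\Bigl(1-\frac{3|e+e'|^2}{16}\Bigr)\le R^2\Bigl(1-\frac{\theta^2}{16}\Bigr)^2.
\]
By convexity, the vertices of both lassos lie in the ball with centre $z$ and radius
\[
R(1-\theta^2/16)+2\eps\le\rho+3\eps-\theta^2/32\le\rho.
\]
Again they commute by $P(\rho)$.
\end{proof}

\subsection{Module relations}

\begin{proposition}\label{prop:injective}
The map $\Gamma\to\wh G$ is injective.
\end{proposition}
\begin{proof}
Let $\widetilde A$ be the kernel of the surjection $\Gamma\to\wh Q$. It consists of the closed chains. By Proposition~\ref{prop:abelian} it is abelian, so $\wh Q$ acts on it by conjugation. We write it additively. Call $f\in\wh F$ \emph{small} if its radius is at most $\eps/2$. In that case $\pi(f)$ is a letter, and we denote its class in $\widetilde A$ by $\langle f\rangle$. Note that $\langle-f\rangle=-\langle f\rangle$, and that $\langle f\rangle=0$ if $\pi(f)=0$.

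Suppose that $f_1,\dots,f_m$ are small and that $\bar q_1,\dots,\bar q_m$ lie in a common ball of radius $1/2$. Then
\begin{equation}\label{eq:linear}
\sum t^{q_i}f_i=0\quad\Longrightarrow\quad\sum q_i\cdot\langle f_i\rangle=0.
\end{equation}
Indeed, after acting by an element of $\wh Q$ we may assume that the ball is $B_{1/2}$. Conjugating the letters $\pi(f_i)$ by straight chains to the $q_i$, we then obtain a null chain to which \eqref{eq:local} applies.

The elements $q\cdot\langle f\rangle$ generate $\widetilde A$. To see this, by Lemma~\ref{lem:lasso} it is enough to consider a closed chain $\beta$ of four letters. Its product is $\pi(f)$ with $f$ of radius at most $4\eps$. Cut $f=\sum t^{q_i}f_i$ into small pieces with $|\bar q_i|\le4\eps$. Then $\beta=\sum q_i\cdot\langle f_i\rangle$ by \eqref{eq:local}.

Now let $x$ lie in the kernel of $\Gamma\to\wh G$, and write $x=\sum q_i\cdot\langle f_i\rangle$. The element $f=\sum t^{q_i}f_i\in\wh F$ satisfies $\pi(f)=0$. By Proposition~\ref{prop:relations} we have $f=\sum h_j\kappa_j$ with $h_j\in\wh\Lambda$. Each $\kappa_j$ has radius zero in $\wh F$. So cutting the $h_j$ expresses $f$ as a finite sum of translates of small elements of the kernel of $\pi$. The classes of these elements are zero. Subtracting them, we may assume that
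\[
x=\sum q_i\cdot\langle f_i\rangle,\qquad\sum t^{q_i}f_i=0.
\]

Cut all the summands $t^{q_i}f_i$ along one grid, whose cubes have diameter $\eps r_k/2$ in the $k$-th term. As in Lemma~\ref{lem:limit}(3), finitely many cubes are involved. Choose a point $d_j\in\wh Q$ in the $j$-th of them, and write the part of $t^{q_i}f_i$ supported in this cube as $t^{d_j}f_{ij}$. Each $f_{ij}$ is small, and $f_{ij}=0$ unless $|\bar d_j-\bar q_i|\le\eps$. By \eqref{eq:linear},
\[
q_i\cdot\langle f_i\rangle=\sum_jd_j\cdot\langle f_{ij}\rangle\qquad\text{for every }i.
\]
For every $j$ we have $\sum_if_{ij}=0$, so \eqref{eq:linear} also gives $\sum_id_j\cdot\langle f_{ij}\rangle=0$. Summing over $j$ yields $x=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main:criterion}(1)]
If $n=0$ the group is abelian, so assume $n\geq1$. We verify the hypotheses of Theorem~\ref{thm:doubling} with $\eta=\eps/(2C_0)$.

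Suppose that (D1) fails. Then there are $r_k\to\infty$ and $g_k\in S_{r_k}$ such that $g_k$ is not a product of at most $k$ elements of $S_{\eta r_k/2}$. By Lemmas~\ref{lem:limit}(1) and~\ref{lem:generate}, the element $(g_k)\in\wh G$ is a finite product of elements of width at most $\eta/4$. For $\omega$-almost all $k$, the $k$-th terms of these factors lie in $S_{\eta r_k/2}$. This is a contradiction.

Suppose that (D2) fails for some $L$. Then there are $r_k\to\infty$ and null words $w_k$ of length at most $L$ over $S_{2\eta r_k}$ such that $\Area_{\cT_{2r_k}}(w_k)\ge k$. For $\omega$-almost all $k$ these words have the same length and the same pattern of signs. They therefore define a word $w$ in elements of $\wh G$ of width at most $2\eta C_0=\eps$, that is, in letters. This word is trivial in $\wh G$. By Proposition~\ref{prop:injective}, it is freely equal to a finite product of conjugates of defining relators of $\Gamma$ and their inverses.

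Let $g_1,\dots,g_m$ be one of these relators. Its vertices have diameter at most $1$. Concatenating light representatives shows that every product $g_1\cdots g_i$ has width at most $1+2\eps<2$. By Lemmas~\ref{lem:limit}(1) and~\ref{lem:fan}, the $k$-th term of the relator has $\cT_{2r_k}$-area at most $m$ for $\omega$-almost all $k$. Only finitely many letters occur in our expression for $w$. Taking their $k$-th terms shows that $\Area_{\cT_{2r_k}}(w_k)$ is bounded on a set of indices in $\omega$, a contradiction.
\end{proof}

\section{Lower bounds and embeddings}\label{sec:applications}

We first complete the proof of Theorem~\ref{main:criterion}. We then show that opposite weights can always be removed by localisation, and deduce the two embedding theorems.

\subsection{Opposite weights}

\begin{proof}[Proof of Theorem~\ref{main:criterion}(2)]
Let $\psi_1,\psi_2$ be places with opposite weights, which we also regard as characters of $G$. By Lemma~\ref{lem:BS}, one of them is archimedean. We may assume that $\psi_1$ takes values in $\C$ with its usual absolute value, and that
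\[
|\psi_2(g)|=|\psi_1(g)|^{-c}\qquad\text{for some }c\ge1.
\]
Indeed, if $\psi_2$ is non-archimedean we raise its absolute value to a suitable power. If it is archimedean, we normalise both places and exchange them if necessary.

Let $\phi_1,\phi_2$ be given by Lemma~\ref{lem:functional}. Choose $\tau\in G$ with $|\psi_1(\tau)|>1$, and $a,b\in A$ with $\phi_1(a)\ne0$ and $\phi_2(b)\ne0$. The maps
\[
d_i(g)=\frac{\phi_i([g,\tau])}{1-\psi_i(\tau)}
\]
satisfy $d_i(gg')=d_i(g)+\psi_i(g)d_i(g')$, vanish on $\tau$, and agree with $\phi_i$ on $A$. Put $y(g)=\min\{1,|d_2(g)|\}$.

Fix a finite presentation whose generators include $\tau,a,b$. To the edge of the Cayley graph from $g$ to $gx$, where $x$ is a generator, assign the number $y(g)(d_1(gx)-d_1(g))$. Assign its negative to the reversed edge. Along a relator based at $g$, the increments of $d_1$ have sum zero and size $O(|\psi_1(g)|)$, while $y$ varies by $O(\min\{1,|\psi_2(g)|\})$. So the sum along this relator is
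\[
O\bigl(|\psi_1(g)|\min\{1,|\psi_1(g)|^{-c}\}\bigr)=O(1),
\]
uniformly in $g$. Hence the sum along any null word is at most a constant times its area.

Let $u=\tau^Na\tau^{-N}$ and $v=\tau^{-N}b\tau^N$. The word $[u,v]$ is null and has length $8N+4$. Its edges labelled $\tau$ contribute nothing, and the other four contribute
\[
\bigl(y(\tau^N)-y(v\tau^N)\bigr)d_1(u)+\bigl(y(u\tau^{-N})-y(\tau^{-N})\bigr)d_1(v).
\]
Here $y(\tau^N)=0$, and $y(v\tau^N)=1$ for large $N$ because $|d_2(v)|\to\infty$. Moreover $d_1(v)\to0$, while $|d_1(u)|=|\psi_1(\tau)|^N|\phi_1(a)|$. So the area of $[u,v]$ grows at least exponentially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:torsion}]
Pass to a subgroup of finite index as in \eqref{eq:ext}, with $A$ the derived subgroup of the given group. As $A$ is a finitely generated module and a torsion group, it has finite exponent. So every place has positive characteristic and is non-archimedean. Thus $A$ is expansive, and it has no opposite weights by Lemma~\ref{lem:BS}. Apply Theorem~\ref{main:criterion}(1).
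\end{proof}

\subsection{Localisation and proof of Theorem~\ref{main:embedding}}
The polynomials in the next lemma are those of Baumslag \cite{Bau}. We add two primes, as in the group $\Z[1/6]\rtimes\Z^2$, to control the archimedean places.

\begin{lemma}\label{lem:localise}
Let $Q$ be a finitely generated abelian group and $M$ a finitely generated $\Z Q$-module. There are elements $z_1,\dots,z_m\in\Z Q$, none of them a zero divisor on $M$, such that
\[
M[z_1^{-1},\dots,z_m^{-1}]\rtimes(Q\times\Z^m)
\]
is finitely presented with polynomially bounded Dehn function. Here the $i$-th generator of $\Z^m$ acts as $z_i$.
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_n$ be a basis of a free abelian subgroup of finite index in $Q$. The zero divisors on $M$ form a finite union of prime ideals. So an infinite family of pairwise comaximal elements contains infinitely many that are not zero divisors on $M$.

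Apply this to the prime numbers, to obtain distinct primes $p_1,p_2$. For each $i$, apply it to the polynomials $f_1=1+t_i$, $f_{j+1}=1+t_if_1\cdots f_j$. This gives a monic polynomial $z_i$ in $t_i$ of positive degree and with constant term $1$. Put $z_{n+1}=p_1$, $z_{n+2}=p_2$ and $m=n+2$. The localised module $A$ is finitely generated over $\Z[\Z^n\times\Z^m]$. It suffices to show that $A$ is expansive and has no opposite weights.

At an archimedean place, $|p_1|>1$ and $|p_2|>1$. In particular $A$ is expansive. A place of opposite weight would have $|p_1|<1$ and $|p_2|<1$. It would then be non-archimedean, which is impossible because $1$ is an integer combination of $p_1$ and $p_2$.

At a non-archimedean place we have $|p_1|,|p_2|\le1$, and for $i\le n$,
\[
|t_i|<1\Rightarrow|z_i|=1,\qquad|t_i|=1\Rightarrow|z_i|\le1,\qquad|t_i|>1\Rightarrow|z_i|>1.
\]
Suppose that two such places have opposite weights. The first and third implications force $|t_i|=1$ at both. Then all the $z_j$ have absolute value at most $1$ at both places, and hence exactly $1$. So the weights are zero, a contradiction.
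\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:embedding}]
Let $H$ be finitely generated and metabelian, with derived subgroup $H'$ and abelianisation $Q$. Let $I_H$ and $I_{H'}$ be the augmentation ideals. Then $M=I_H/I_{H'}I_H$ is a finitely generated $\Z Q$-module, and there is a standard exact sequence
\[
0\to H'\to M\to I_Q\to0
\]
in which $h\in H'$ maps to $h-1$ \cite[Section VI.6]{HS}. Consequently the Magnus homomorphism $h\mapsto(h-1,hH')$ embeds $H$ in $M\rtimes Q$. This group embeds in the metabelian group of Lemma~\ref{lem:localise}, since we invert no zero divisors.
\end{proof}

\subsection{Solvable linear groups}
Let $U_d(R)$ be the group of upper unitriangular $d\times d$ matrices over a commutative ring $R$. A homomorphism $Q\to R^\times$ makes $Q^d$ act on it through diagonal matrices.

\begin{proposition}\label{prop:borel}
Let $Q$ be a finitely generated abelian group with a homomorphism to $R^\times$ whose image generates $R$ as a ring. If $R\rtimes Q$ is finitely presented with polynomially bounded Dehn function, then so is $B=U_d(R)\rtimes Q^d$.
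\end{proposition}
\begin{proof}
Put $T=Q^d$. For a root $\alpha=(i,j)$ with $i<j$, let $x_\alpha$ be the elementary matrix with entry $1$ in position $(i,j)$. We also write $\alpha$ for the map $T\to Q$, $v\mapsto v_iv_j^{-1}$. The subgroup $B_\alpha=\langle x_\alpha,T\rangle$ is isomorphic to $(R\rtimes Q)\times Q^{d-1}$, so it has polynomially bounded Dehn function.

Take as generators of $B$ the $x_\alpha$ and a finite generating set of $T$. Take as relators those of finite presentations of $T$ and of all the $B_\alpha$, together with the relations expressing $[x_\alpha^{\pm1},x_\beta^{\pm1}]$ as $x_{\alpha+\beta}^{\pm1}$ or $1$, for $\alpha\ne\beta$. An \emph{$\alpha$-syllable of size $m$} is a conjugate of $x_\alpha^{\pm1}$ by a word of length at most $m$ in the generators of $T$.

Adjacent syllables of size $m$ with distinct roots $\alpha,\beta$ can be exchanged at a cost polynomial in $m$. Indeed, $(\alpha,\beta)\colon T\to Q^2$ is a split surjection. So, using $B_\alpha$ and $B_\beta$, we can rewrite both syllables with a common conjugator of length $O(m)$. We apply one commutator relation and then restore the original conjugators. This creates at most one new syllable, which has root $\alpha+\beta$ and size $O(m)$.

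A null word of length $N$ is freely equal to a product of at most $N$ syllables of size $N$, followed by a null word of length at most $N$ in $T$. We remove the latter, and treat the roots in order of increasing height $j-i$. At the stage of $\alpha$ we move all $\alpha$-syllables to the left of the part not yet collected. The new syllables have greater height than $\alpha$. Exchanging them with $\alpha$-syllables creates nothing further, since $2\alpha+\beta$ is not a root. So one stage turns $L$ syllables into at most $L+L^2$, uses polynomially many exchanges, and multiplies the sizes by a bounded factor.

After boundedly many stages we reach a product $\prod_\alpha w_\alpha$ of polynomial length, with $w_\alpha$ a product of $\alpha$-syllables. By uniqueness of the factorisation in $U_d(R)$, each $w_\alpha$ is null in $B_\alpha$. It therefore has polynomial area.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:linear}]
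Let $H\le\mathrm{GL}_d(K)$ be finitely generated and solvable, with $K$ algebraically closed. By the Lie--Kolchin--Mal'cev theorem, after conjugation $H$ has a normal subgroup $H_0$ of finite index consisting of upper triangular matrices. Let $Q_0\le K^\times$ be generated by the non-zero entries of a finite symmetric generating set of $H_0$, and let $R_0\subset K$ be the ring generated by $Q_0$. Then $H_0\le U_d(R_0)\rtimes Q_0^d$.

Lemma~\ref{lem:localise}, applied to the module $R_0$, gives a ring $R$ with $R_0\subset R\subset K$ and a group $Q=Q_0\times\Z^m$ satisfying the hypotheses of Proposition~\ref{prop:borel}. So $H_0$ embeds in the solvable group $B=U_d(R)\rtimes Q^d$, which has polynomially bounded Dehn function. The group $B$ is linear over a rational function field in $m$ variables over $K$. Indeed, it embeds in $\mathrm{GL}_d(K)\times Q^d$, and $Q$ embeds in the multiplicative group of that field.

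By the Kaloujnine--Krasner theorem, $H$ embeds in $B\wr(H/H_0)$. This group is solvable and linear, and contains a finite direct power of $B$ with finite index.
\end{proof}

\appendix
\section{Estimates for Laurent polynomials}\label{sec:appendix}

We keep the assumptions and notation of Section~\ref{sec:upper}. Implicit constants depend only on $A$ and its chosen generators.

\subsection{Proof of Proposition~\ref{prop:carry}}
The construction of $\nu$ is standard in algebraic dynamics; compare \cite{Sch}. Let $p_1,\dots,p_l$ generate $\Ann A$. Since $A$ is expansive, the polynomial $p=\sum p_i(t)p_i(t^{-1})\in\Ann A$ is strictly positive on the unit torus. By Wiener's lemma it has an inverse in $\ell^1(\Z^n)$, with real coefficients. Approximating this inverse, we find $h\in\Lambda$ and an integer $m\ge1$ with $\|1-hp/m\|_1\le1/2$. Put $\nu=hp$ and $\mu=m-\nu$. Then $\|\mu\|_1\le m/2$, and so
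\[
\|\nu f\|_\infty\ge\tfrac m2\|f\|_\infty\ge\tfrac12\|f\|_\infty.
\]

Given $f$, divide each coefficient by $m$, rounding towards zero. This gives $f=mg+g'$ with $\|g\|_\infty\le\|f\|_\infty/m$ and $\|g'\|_\infty<m$, and with both supports contained in $\supp f$. Then $f=\nu g+(\mu g+g')$, where
\[
\|\mu g+g'\|_\infty\le\tfrac12\|f\|_\infty+m,\qquad\rad(\mu g+g')\le\rad f+\rad\mu.
\]
Repeat the procedure on the remainder, for a total of $\lceil\log_2(2+\|f\|_\infty)\rceil$ steps. The final remainder has coefficients of size at most $2m+1$, and the bounds on the radii follow. \qed

\subsection{Proof of Proposition~\ref{prop:relations}}
We first obtain a derivation with exponentially large coefficients, and then shrink them by carrying.

Let $e_1,\dots,e_s$ be the basis of $F$, and put $I=\ker\pi\cap\Z[t_1,\dots,t_n]^s$. Order the monomials $t^qe_j$ lexicographically by $(q_1+\dots+q_n,q_1,\dots,q_n,j)$. There are non-zero $\kappa_1,\dots,\kappa_{l'}\in I$ such that the leading term of every non-zero element of $I$ is a multiple of the leading term of one $\kappa_i$. This is a strong Gr\"obner basis; see \cite[Section 4.5]{AL} for ideals, and the following argument in general. For a monomial $X$, let $c_X\ge0$ generate the ideal formed by $0$ and the leading coefficients of elements of $I$ with leading monomial $X$. Finitely many of the terms $c_XX$ generate the same module as all of them. Hence each $c_X$ is the greatest common divisor of a subset of a fixed finite set, and only finitely many values occur. For each non-zero value, Dickson's lemma gives finitely many minimal monomials with that value.

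Let $K$ be an integer greater than $s$ and than all exponents occurring in the $\kappa_i$. Define
\[
\wt(t^qe_j)=K^{n+1}(q_1+\dots+q_n)+K^nq_1+\dots+Kq_n+j.
\]
In each $\kappa_i$, the weight of the leading monomial exceeds all other weights by at least $1$. Choose $b\geq2$ with $b\ge2\|\kappa_i\|_1$ for all $i$, and put
\[
P\Bigl(\sum c_XX\Bigr)=\sum|c_X|\,b^{\wt X}.
\]
A division step cancels the leading term of an element of $I$, of weight $w$ say, by subtracting some $ct^q\kappa_i$. This removes at least $|c|b^w$ from $P$ and adds at most $|c|b^w/2$. So $P$ decreases by at least $|c|/2$. Division does not increase the degree, and it ends at zero. Thus every $f\in I$ is a combination of the $\kappa_i$ whose coefficients have degree at most $\deg f$ and total $\ell^1$-norm at most $2P(f)$.

An arbitrary $f\in\ker\pi$ can be moved into $I$ by a monomial of degree $O(1+\rad f)$. We conclude that $f=\sum g_i\kappa_i$, where both $\rad g_i$ and $\log(2+\|g_i\|_\infty)$ are $O(\rho)$, with
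\[
\rho=\rad f+\log(2+\|f\|_\infty).
\]

By Proposition~\ref{prop:carry} we can write $g_i=\nu g_i'+g_i''$, with $\|g_i''\|_\infty=O(1)$ and both radii $O(\rho)$. Put $h=\sum g_i'\kappa_i\in F$, with coordinates $h_j$. Then $\rad h=O(\rho)$ and
\[
f=\sum_ig_i''\kappa_i+\sum_jh_j\cdot(\nu e_j),\qquad
\|h\|_\infty\le2\Bigl\|f-\sum_ig_i''\kappa_i\Bigr\|_\infty=O(1+\|f\|_\infty).
\]
The elements $\nu e_j$ lie in $\ker\pi$. Adding them to the list of the $\kappa_i$ completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:push}}
For $\chi\in\R^n$ define a submultiplicative norm on $\Lambda$ by
\[
\Bigl\|\sum c_qt^q\Bigr\|_\chi=\sum|c_q|\,e^{-\langle\chi,q\rangle}.
\]

\begin{lemma}\label{lem:berkovich}
If $\chi$ is not a weight of $A$, then some $\lambda\in1+\Ann A$ satisfies $\|\lambda\|_\chi<1/3$.
\end{lemma}
\begin{proof}
By taking powers, it suffices to achieve $\|\lambda\|_\chi<1$. If this is impossible, then $1$ has norm $1$ for the quotient seminorm on $\Lambda/\Ann A$. The completion of this ring is then a non-zero commutative Banach ring. By \cite[Theorem 1.2.1]{Ber}, every such ring has a non-zero multiplicative seminorm $|\cdot|$ bounded by its norm. The kernel of $|\cdot|$ in $\Lambda$ is prime, and passing to the field of fractions gives a place of $A$. We have $|t^q|\le e^{-\langle\chi,q\rangle}$ for every $q$. Replacing $q$ by $-q$ gives equality, so $\chi$ is a weight.
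\end{proof}

By Proposition~\ref{prop:carry} there is $C'\ge1$ such that every integer $c$ is congruent modulo $\Ann A$ to some $d_c\in\Lambda$ with
\[
\|d_c\|_\infty\le C',\qquad\rad d_c\le C'\log(2+|c|).
\]
Put $\delta=1/(2C')$. For a unit vector $\xi$, at least one of $\delta\xi$ and $-\delta\xi$ is not a weight. By Lemma~\ref{lem:berkovich} and compactness, there are $\lambda_1,\dots,\lambda_m\in1+\Ann A$ such that the open set
\[
U=\{\xi:|\xi|=1\text{ and }\|\lambda_i\|_{\delta\xi}<1/3\text{ for some }i\}
\]
contains one point of each antipodal pair. Its complement in the sphere is compact and contains no antipodal pair. This proves (1).

For (2), suppose that $\|\lambda_i\|_{\delta\xi}<1/3$, and write $\lambda_i^\ell=\sum c_qt^q$. Whenever $c_q\ne0$ we have
\[
1\le|c_q|\le3^{-\ell}e^{\delta\langle\xi,q\rangle}.
\]
Hence $\langle\xi,q\rangle\ge\ell/\delta\ge2\ell$. Also $2+|c_q|\le3|c_q|\le e^{\delta\langle\xi,q\rangle}$, so that $\rad d_{c_q}\le\langle\xi,q\rangle/2$. Put
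\[
\lambda=\sum_{c_q\ne0}t^qd_{c_q}\in1+\Ann A.
\]
Every exponent $q'$ occurring in the summand indexed by $q$ satisfies $\langle\xi,q'\rangle\ge\langle\xi,q\rangle/2\ge\ell$ and $|q'|\le2|q|\le2\ell\rad\lambda_i$. There are $O(\ell^n)$ summands, each with bounded coefficients, so $\|\lambda\|_\infty=O(\ell^n)$. \qed

\end{document}
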